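\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title{THE SHARP SUBSPACE THEOREM FOR PLANE ALGEBRAIC POINTS OF LARGE DEGREE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Levin conjectured that the best constant in the Subspace Theorem for lines in general position in $\P^2$ and algebraic points of degree at most $\delta$ is $3\delta$. We prove this for every $\delta$ above an absolute bound, over all number fields and for all finite sets of places.
\end{abstract}

\section{Introduction and statements}
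Let $k$ be a number field and $S$ a finite set of places of $k$. We normalize the absolute values so that $h(P)=\sum_v\log\|P\|_v$ is the absolute height on $\P^2(k)$, and we extend each of them to $\bar k$. A line over $k$ is identified with a linear form $L$ defining it. For $P\in\P^2(\bar k)\setminus L$ with conjugates $P_1,\dots,P_\delta$ over $k$, put
$$\lambda_{L,v}(P):=\log\frac{\|P\|_v}{|L(P)|_v},\qquad m_S(L,P):=\frac1\delta\sum_{v\in S}\sum_{p=1}^\delta\lambda_{L,v}(P_p).$$

\begin{definition}
Let $\mathcal C(\delta)$ be the infimum of the numbers $C$ with the following property. For all $k$, $S$ and all lines $L_1,\dots,L_q$ over $k$ in general position, the inequality
$$\sum_{j=1}^q m_S(L_j,P)\leq C\,h(P)$$
holds for all $P$ with $[k(P):k]\leq\delta$ outside a finite union of lines.
\end{definition}

Schmidt's Subspace Theorem gives $\mathcal C(1)=3$. On $\P^1$ the corresponding constant is $2\delta$, by Wirsing's theorem \cite{W}. The finiteness of $\mathcal C(\delta)$ is a case of a conjecture of Schlickewei, which Levin \cite{L} proved in 2014.

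\begin{theorem}[Levin]
We have $\mathcal C(2)\leq 15/2$, and $\mathcal C(\delta)\leq 4\delta^2\frac{2\delta-1}{4\delta-3}$ for all $\delta$.
\end{theorem}

In the same paper Levin conjectured that the true value is $3\delta$. Recently, Ru and Wang \cite{RW} obtained Nochka's constant $2N-n+1$ for divisors in $N$-subgeneral position on a variety of dimension $n$. Applied to the subvarieties of $\Sym^\delta\P^2$, where $N=2\delta$, their theorem gives a bound of size $4\delta$. Our result is the following.

\begin{theorem}\label{main}
There is an absolute constant $\delta_0$ such that $\mathcal C(\delta)=3\delta$ for all $\delta\geq\delta_0$. In particular, $\mathcal C(\delta)-3\delta$ is bounded.
\end{theorem}

We have not computed $\delta_0$, and the value given by the proof is very large. The conjecture for the finitely many smaller degrees is not settled here. The exceptional lines may depend on all the data.

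The proof takes place on a subvariety $Y$ of $\Sym^\delta\P^2$, as in \cite{L}, and has three parts. In Section 2 we construct Nochka weights from the Chow weights of $Y$. Chow and Hilbert weights are used as in Evertse--Ferretti \cite{EF}. They were combined with the weights of Nochka \cite{N} by Dethloff, Tan and Thai \cite{DTT}, and our optimization argument is close to \cite[Proposition 2.4]{RW}. The new point is that the weights come with a cycle of large dimension, which produces a gain proportional to $\dim Y$. In Section 3 we describe the almost extremal cases when $\dim Y$ is bounded. In Section 4 we estimate the contribution of conjugates that are close to two lines at once. Section 5 puts these parts together.

We finally recall why $\mathcal C(\delta)\geq3\delta$. Take $2\delta$ general points on a smooth conic, the tangents at these points, and $\delta$ chords joining them in pairs. These $3\delta$ lines are in general position. Let $\varphi$ be a function of degree $\delta$ on the conic whose zeros and poles are the chosen points. If $\varphi(P)$ is an $S$-unit, then $P$ has degree at most $\delta$ and $\sum_j m_S(L_j,P)=3\delta h(P)+O(1)$.

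\section{Nochka weights for divisors in subgeneral position}
For $u\in\R^Q_{\geq0}$, let $|u|$ be the sum and $\|u\|$ the maximum of its coordinates. For a set $X$ of indices, $u_X$ is the restriction of $u$ to $X$, extended by zero, and $u(X):=|u_X|$. The vectors $u\wedge t:=\min(u,t)$ and $(u-t)_+$ are formed coordinatewise.

Let $W\subset\P^{Q-1}$ be an irreducible variety. In its Chow form, give the weight $u_j$ to the coefficients of the coordinate $z_j$. Let $e_W(u)$ be the largest weight of a monomial, divided by $\deg W$. The function $e_W$ is nondecreasing, positively homogeneous and subadditive. Adding $t$ to all coordinates adds $(\dim W+1)t$ to it. For $u\geq0$, Mumford's formula \cite[Proposition 2.11]{M} reads
\begin{equation}\label{mum}
e_W(u)=\lim_{m\to\infty}\frac{\dim W+1}{mH_W(m)}\int_0^\infty\dim F^a_{m,u}\,da .
\end{equation}
Here $H_W$ is the Hilbert function, and $F^a_{m,u}$ is the span on $W$ of the monomials of degree $m$ and weight at least $a$.

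By a \emph{cycle} we mean a finite sum $\phi=\sum\phi_W[W]$ with real $\phi_W\geq0$, where the dimensions may differ. Its \emph{mass} is $\sum\phi_W$. Put $e_\phi:=\sum\phi_We_W$ and $D(\phi):=\sum\phi_W(\dim W+1)$.

\begin{lemma}\label{degen}
Let $w\geq0$ have support $B$, and let $\gamma\in\R^B$ be a subgradient at $w$ of the restriction of $e_\phi$ to $\R^B$. Then $\gamma\geq0$, and there is a cycle $\phi'$ supported in $\supp\phi\cap\{z_j=0,\ j\in B\}$, of mass at most that of $\phi$, such that
$$e_\phi(u)\geq\langle\gamma,u\rangle+e_{\phi'}(u)\quad(u\in\R^Q),\qquad D(\phi)=|\gamma|+D(\phi').$$
\end{lemma}
\begin{proof}
The restriction of $e_\phi$ is the support function of a polytope, and the subgradients at $w$ form a face. By convexity we may take $\gamma$ to be a vertex of this face. Then $\gamma$ is the only point of the polytope maximizing some positive integral vector $w'\in\R^B$.

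Let each $W$ degenerate under $z_j\mapsto\lambda^{w'_j}z_j$, $\lambda\to\infty$. The Chow form of the limit cycle is the part of highest $w'$-weight of the Chow form of $W$ (see \cite{KSZ}). By the choice of $w'$, this part is an eigenvector of the torus $\mathbb G_m^B$. Hence every component of the limit is invariant under this torus. It is therefore the join of a coordinate subspace, indexed by some $\sigma\subset B$, and a possibly empty variety $W'\subset\{z_B=0\}$. Every equation of $W$, with $z_B$ set to zero, vanishes on the limit, so $W'\subset W$. The function $e$ of the join is $\sum_{j\in\sigma}u_j+e_{W'}(u)$. It remains to average over the components, weighted by their shares of the degree.
\end{proof}

\begin{lemma}\label{trunc}
Let $u\geq0$, $t\geq0$ and $n=\dim W$.

$(i)$ If the $z_j$ with $u_j\geq t$ have no common zero on $W$, then $$e_W(u)\geq(n+1)t+e_W((u-t)_+).$$

$(ii)$ If $W$ lies in no coordinate hyperplane and $u\neq0$, then
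$$e_W(u)\geq e_W(u\wedge t)+\|u\|\,(1-t/\|u\|)_+^{n+1}.$$
In particular, $e_W(u)\geq\|u\|$.
\end{lemma}
\begin{proof}
$(i)$ Apply Lemma \ref{degen} with $B=\{j:u_j\geq t\}$ and $w=(u-t+\epsilon)_B$. Then $\phi'=0$ and $|\gamma|=n+1$. So $e_W(u)\geq\langle\gamma,u\rangle=e_W(w)+(n+1)(t-\epsilon)$. Let $\epsilon\to0$.

$(ii)$ The space $F^a_{m,u\wedge t}$ lies in $F^a_{m,u}$ and is zero for $a>tm$. If $u_j=\|u\|$, then $F^a_{m,u}$ contains all multiples of $z_j^{\lceil a/\|u\|\rceil}$. By \eqref{mum}, $e_W(u)-e_W(u\wedge t)\geq(n+1)\int_t^\infty(1-a/\|u\|)_+^n\,da$.
\end{proof}

In the rest of this section and in the next one, $Y\subset\P^{Q-1}$ is irreducible of dimension $d$ and lies in no coordinate hyperplane. We assume that $N<q\leq Q$ and that at most $N$ of $z_1,\dots,z_q$ vanish at any point of $Y$. We write $e:=e_Y$ and regard $\R^q$ as a subspace of $\R^Q$. For $A\subset\{1,\dots,q\}$, let $A'$ be its complement in $\{1,\dots,q\}$, and put $Y_A:=Y\cap\{z_A=0\}$.

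\begin{proposition}\label{weights}
Let $C>N$. There exist a set $A$ with $\#A=N-s$, $s\geq0$, a number $\kappa>0$, a cycle $\phi$ on $Y_A$, and weights $\omega\in[0,1]^q$ equal to $1$ on $A'$, with the following properties. Put $c:=1-\omega$ and $D:=D(\phi)$.

$(i)$ $\kappa(d+1)+|c|=C$, $\ \kappa D=C-\#A$, and $D\leq s+1$.

$(ii)$ $\kappa e(u)\geq\langle\omega,u_A\rangle+\kappa e_\phi(u)$ for all $u\in\R^Q_{\geq0}$.

$(iii)$ $\kappa e_\phi(u)\geq|u|$ if $u\geq0$ is supported on at most $s$ elements of $A'$.
\end{proposition}
\begin{proof}
Consider the triples $(A,\beta,\phi)$, where $\#A\leq N$, $\beta\in\R^A_{\geq0}$, and $\phi\neq0$ is a cycle on $Y_A$ of mass at most $1$, such that
$$e\geq\langle\beta,\cdot\rangle+e_\phi,\qquad|\beta|+D(\phi)=d+1,\qquad\kappa\beta\leq1\ \text{ for }\kappa:=\frac{C-\#A}{D(\phi)}.$$
One such triple is $(\varnothing,0,[Y])$. Choose one with $\#A$ maximal, and put $\omega_A:=\kappa\beta$. Any $s+1$ coordinates indexed by $A'$ have no common zero on $Y_A$, so $\dim Y_A\leq s$. This gives (i) and (ii).

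Suppose that (iii) fails. For $a\geq0$ put $g(a):=aD+\max(|w|-ae_\phi(w))$, where $w\in[0,1]^{A'}$ has at most $s$ nonzero coordinates. Then $g(0)\leq s<C-\#A<g(\kappa)$, so $g(a)=C-\#A$ for some $a\in(0,\kappa)$. Let $w$ be a maximizer for this $a$, with support $B$. Since $aD<C-\#A$, the set $B$ is not empty.

The vector $w$ maximizes a concave function on $[0,1]^B$. Hence there is a subgradient $\gamma$ as in Lemma \ref{degen} with $a\gamma_j\leq1$, and with equality when $w_j<1$. Since $e_\phi(w)=\langle\gamma,w\rangle$, the maximum equals $\#B-a|\gamma|$. The cycle $\phi'$ of that lemma therefore satisfies $aD(\phi')=C-\#A-\#B>0$. So $(A\cup B,\beta+\gamma,\phi')$ is again one of our triples, a contradiction.
\end{proof}

For $u\in\R^q_{\geq0}$, let $\ell(u)$ be the $(s+1)$-th largest coordinate of $u_{A'}$. Proposition \ref{weights} and Lemma \ref{trunc}(i) give
\begin{equation}\label{basic}
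\kappa e(u)\geq\langle\omega,u\rangle+(C-\#A)\ell(u)-|u_{A'}\wedge\ell(u)|.
\end{equation}

\section{Almost extremal families}
From now on $N=2\delta$. Let $x\in\R^q_{\geq0}$ have at most $\delta$ nonzero coordinates. Let $x_{(1)}\geq x_{(2)}\geq\cdots$ be its coordinates, and let $n(t)$ be the number of those that exceed $t$. Put
$$\Delta(x):=\min_\theta\sum_{i=1}^\delta|x_{(i)}-\theta|=\int_0^\infty\min\{n(t),\delta-n(t)\}\,dt .$$
The function $\Delta$ is $1$-Lipschitz for the $\ell^1$-norm. It is subadditive when $x$ is split into parts with disjoint supports.

\begin{theorem}\label{stab}
Let $2\leq d\leq d_0$, and let $\delta$ be large in terms of $d_0$ only. Consider a finite family of vectors $x\in\R^q_{\geq0}$, each with at most $\delta$ nonzero coordinates, and let $\mu$ be its sum. Assume that
$$\sum e(x)\leq d+1,\qquad\|\mu\|\leq1,\qquad E:=3\delta-|\mu|\leq3\sqrt\delta .$$
Then $\sum\Delta(x)\leq\frac12E\sqrt\delta$. In particular, $E\geq0$.
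\end{theorem}

We need a lemma, whose proof uses Lindley's recursion from queueing theory.

\begin{lemma}\label{queue}
Consider a finite family of vectors $u\in\R^q_{\geq0}$ with sum $n$. There are numbers $t_u\geq0$ such that, with $\tau:=\sum t_u$ and $J:=\{j:n_j>\tau\}$,

$(i)$ $\sum e(u)\geq(d+1)\tau+e((n-\tau)_+)$,

$(ii)$ $|n\wedge\tau|\leq N\tau+\sum|u_{J'}\wedge t_u|$,

$(iii)$ $\#(J\cup\{j:u_j>t_u\})\leq N$ for every $u$.
\end{lemma}
\begin{proof}
Number the vectors $u^1,\dots,u^r$. Given $w^0\geq0$, let $t_i$ be the $(N+1)$-th largest coordinate of $w^{i-1}+u^i$, and put $w^i:=(w^{i-1}+u^i-t_i)_+$. The map $w^0\mapsto(1-\epsilon)w^r$ is continuous and preserves the box $0\leq w^0\leq n/\epsilon$. Take a fixed point. Then all $w^i$ have at most $N$ nonzero coordinates. Lemma \ref{trunc}(i) gives $e(w^i)+(d+1)t_i\leq e(w^{i-1})+e(u^i)$, and so
$$e(\epsilon w^r)+(d+1)\sum t_i\leq\sum e(u^i).$$
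Moreover,
$$n=\epsilon w^r+\sum_i(w^{i-1}+u^i)\wedge t_i .$$
Let $\epsilon\to0$ along a sequence on which $\epsilon w^r$ and the $t_i$ converge. If $\lim\epsilon w^r_j=0$, then $n_j\leq\tau$. Otherwise $w^i_j\to\infty$ for all $i$, and the limit is $n_j-\tau$. Thus $\epsilon w^r\to(n-\tau)_+$, and eventually $J\subset\supp w^i$ for all $i$. This gives (i) and (iii). It also gives $|(w^{i-1}+u^i)\wedge t_i|\leq Nt_i+|u^i_{J'}\wedge t_i|$, which implies (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
By Lemma \ref{trunc}(ii), $\sum\|x\|\leq d+1$. If $d=2$, then $\sum\Delta(x)\leq\sum(\delta\|x\|-|x|)\leq E$, and we are done. Assume that $d\geq3$.

By \eqref{basic}, if the weights for some $C$ satisfy $C-\#A\geq\delta$, then $|\mu|\leq\kappa(d+1)+|c|=C$. For $C=3\delta-1$ we have $s+1\geq D\geq4(\delta-1)/(3\delta-1)>1$, so this condition holds. Hence $E\geq1$.

Suppose that there is a sequence of counterexamples with $\delta\to\infty$. The symbols $O$, $o$, $\gg$ refer to this sequence, and we pass to subsequences freely. We shall show that $\sum\Delta(x)=o(E\sqrt\delta)$, which is a contradiction.

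\medskip
{\bf Step 1: Inner and outer vectors.} Take the weights for $C=3\delta-2E$. Since $|\mu|>C$, we have $s<2E$. Therefore $\kappa\gg\delta$ and
\begin{equation}\label{kap}
\kappa(d+1)=3\delta-|c|-2E=\delta+\omega(A)+O(E).
\end{equation}
The function $\xi(u):=\kappa e(u)-\langle\omega,u\rangle+2E\|u\|$ is homogeneous and subadditive. If $u_{A'}$ has at most $\delta$ nonzero coordinates, then \eqref{basic} gives
\begin{equation}\label{xi}
\xi(u)\geq\delta\ell(u)-|u_{A'}\wedge\ell(u)|\geq0 .
\end{equation}
The hypotheses and \eqref{kap} give
\begin{equation}\label{slack}
\sum\xi(x)+\langle c,1-\mu\rangle=O(E).
\end{equation}

Discard the $x$ with $|x|\leq\kappa\|x\|/2$. They satisfy $|x|\leq\xi(x)$. For each remaining $x$, let $i:=\#\supp x_A$. Then $i\,\ell(x)\leq\xi(x)$ by \eqref{xi}, so
$$x(A)\,x(A')\leq i\|x\|\,(\delta\ell(x)+s\|x\|)\leq\delta\|x\|\,(\xi(x)+s\|x\|).$$
The larger factor on the left is at least $\kappa\|x\|/4$. So the smaller one is $O(\xi(x)+E\|x\|)$, and we delete the corresponding part of $x$.

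These operations remove a total of $O(E)$ from $|\mu|$. They change $\sum\Delta(x)$ by $O(E)$ and preserve \eqref{slack}. We keep the value of $E$. Now every $x$ satisfies $|x|\gg\delta\|x\|$, and it is either \emph{inner} (supported in $A$) or \emph{outer} (supported in $A'$). An outer $x$ has $\Delta(x)\leq\xi(x)+s\|x\|$, so only the inner vectors remain to be treated. Since $\kappa\|x\|\leq\langle\omega,x\rangle+\xi(x)$ and $\mu(A)\geq|c|-O(E)$, we have
\begin{equation}\label{om}
\langle\omega,\mu_A\rangle\geq\kappa|c|/\delta-O(E).
\end{equation}

A \emph{block} is a positive multiple $V$ of a member of the family such that $\xi(V)=O(E)$, $\|V\|=O(1)$, and $\delta-O(E)$ coordinates of $V$ are at least $1$. Suppose that a set $X$ and numbers $t_x\geq0$, given on a subfamily, satisfy
\begin{equation}\label{select}
\sum t_x\gg1,\qquad\sum(\delta t_x-|x_X\wedge t_x|)=O(E).
\end{equation}
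By averaging, some $x$ in the subfamily has $\xi(x)+E\|x\|+\delta t_x-|x_X\wedge t_x|=O(Et_x)$. Then $2x/t_x$ is a block whose support lies in $X$ up to $O(E)$ indices.

We have $\mu(A')\geq\delta-O(E)$. So \eqref{select} holds for the outer vectors, with $t_x=\ell(x)$ and $X=A'$. This gives an outer block $V_1$.

\medskip
{\bf Step 2: Use of Lemma \ref{queue}.} We shall apply the lemma to families made of bounded multiples of $V_1$ and of the vectors $x$. Then $\tau=O(1)$. Suppose that $(n-\tau)_+$ has sum $O(E)$ outside $A\cup\supp V_1$. Then Lemma \ref{queue}(i), \eqref{xi} and \eqref{slack} give
\begin{equation}\label{cost}
\kappa(d+1)\tau\leq\langle\omega,n\wedge\tau\rangle+O(E).
\end{equation}
Put $g_u:=\delta t_u-|u_{J'}\wedge t_u|$. By \eqref{kap}, \eqref{cost} and Lemma \ref{queue}(ii),
\begin{equation}\label{gap}
\sum t_u\,\#(J\cap\supp u)\leq\sum g_u\leq\langle c,(\tau-n)_+\rangle+O(E).
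\end{equation}

First take the family formed by the inner vectors and $2V_1$. From now on $t_x,g_x,\tau,J$ refer to this family. By \eqref{kap} and \eqref{cost}, $\sum_{j\in A}\omega_j(\tau-\mu_j)_+=O(E)$. From \eqref{om} and $\omega(A)=\#A-|c|$ we get $\omega(A)\gg\delta$. Hence $\tau\leq1+O(E/\delta)$. Using \eqref{slack} and \eqref{gap}, we obtain
\begin{equation}\label{full}
\sum_{j\in A}(\tau-\mu_j)_+=O(E),\qquad\sum g_u=O(E).
\end{equation}
The set $J$ contains $\delta-O(E)$ elements of $\supp V_1$. So $t_{2V_1}=O(E/\delta)$, and the $t_x$ have sum $\tau-O(E/\delta)$. Put $J_0:=J\cap A$ and $r:=\delta-\#J_0$. Then $0\leq N-\#J=r+O(E)$. Below, sums over $x$ run over the inner vectors.

\medskip
{\bf Case 1: $\tau\gg1$.} Put $\rho:=\sum t_x\,\omega(A\setminus\supp x)$. We first show that $\rho\gg\delta$. By \eqref{gap} and \eqref{full}, $\rho\geq\tau\omega(J_0)-O(E)$. We also have
$$\langle\omega,x\wedge t_x\rangle\geq t_x\,\omega(\supp x)-g_x,\qquad\langle\omega,\mu_A\rangle\leq\tau\omega(A)+\omega(J_0).$$
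Hence $\sum\langle\omega,(x-t_x)_+\rangle=O(\rho+E)$. On the other hand, Lemma \ref{trunc}(ii) and $\xi(x\wedge t_x)\geq0$ give
$$\kappa\|x\|\,(1-t_x/\|x\|)_+^{d+1}\leq\xi(x)+\langle\omega,(x-t_x)_+\rangle .$$
By \eqref{full}, $\sum\|x\|\geq\mu(A)/\delta\geq2\tau-o(1)$. By Jensen's inequality, the left sides have sum $\gg\delta$. So $\rho\gg\delta$.

It follows that \eqref{select} holds for a subfamily on which $\omega(A\setminus\supp x)\gg\delta$. We get an inner block $V_2$ such that $X:=A\setminus\supp V_2$ has $\omega(X)\gg\delta$.

Choose $k_0=O(E)$ such that more than $N-k_0$ coordinates of $V_1+V_2$ are at least $1$. Let $\theta_x$ be the $k_0$-th largest coordinate of $x_X$, and put $u:=x+\theta_x(V_1+V_2)$. By Lemma \ref{trunc}(i) and $\xi((u-\theta_x)_+)\geq0$, we have $\kappa(d+1)\theta_x\leq\langle\omega,u\wedge\theta_x\rangle+\xi(u)$. With \eqref{kap}, this gives
$$\theta_x\,\omega(X)\leq\langle\omega,x_X\rangle+\xi(x)+O(E\theta_x).$$
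We sum over $x$ and use \eqref{slack}. Since $\omega(X)\leq\#X$ and $\#X\geq\delta-s$, we get
$$\sum\theta_x\leq1-\frac{\#X-\mu(X)}{\omega(X)}+O\Big(\frac E\delta\Big)\leq\frac{\mu(X)}{\delta}+O\Big(\frac E\delta\Big).$$
Also $\sum|(x_X-\theta_x)_+|=O(E)$. Therefore
$$\sum(\delta\theta_x-|x_X\wedge\theta_x|)=O(E),\qquad\sum\Delta(x_X)=O(E).$$

By \eqref{full}, $\mu(X)\gg\delta$. So \eqref{select} holds for the numbers $\theta_x$ and gives a block $V_3$ supported in $X$ up to $O(E)$ indices. Put $X_3:=A\setminus\supp V_3$. From $\kappa\|V_2\|\leq\langle\omega,V_2\rangle+O(E)$ we get $\omega(\supp V_2)\gg\delta$, and so $\omega(X_3)\gg\delta$. The same argument with $V_3$ in place of $V_2$ gives $\sum\Delta(x_{X_3})=O(E)$. Up to $O(E)$ indices, $X$ and $X_3$ form a partition of $A$. Hence $\sum\Delta(x)=O(E)$.

\medskip
{\bf Case 2: $\tau=o(1)$.} On $A\setminus J_0$ we have $\mu_j\leq\tau$. By \eqref{slack},
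$$c(A\setminus J_0)=O(E),\qquad\omega(A\setminus J_0)\geq\delta-O(E).$$

We first find a second outer block. For each $j$, those of the numbers $4^i\mu_j$ that are less than $4$ have sum at most $16/3$. Since $\#J_0\leq\delta+O(E)$, there is $\Lambda\in\{4,4^2,\dots,4^{20}\}$ with
\begin{equation}\label{pigeon}
\sum_{j\in A,\ \Lambda\mu_j<4}\Lambda\mu_j\leq\delta/2 .
\end{equation}
Apply Lemma \ref{queue} to the family formed by $\Lambda$ times the inner vectors, $\Lambda V_1$, and the outer vectors. Mark its data with a tilde. As $\tilde n\geq\mu$, parts (ii) and (iii) give $|\mu|\leq3\delta\tilde\tau+N(1-\tilde\tau)_+$. So $\tilde\tau\geq1-O(E/\delta)$, and the supposition of Step 2 holds. Now \eqref{kap} and \eqref{cost} give $\tilde\tau\,\omega(A\setminus J_0)\leq3\delta+o(\delta)$, so $\tilde\tau<4$. By \eqref{gap},
$$\sum\tilde g_u\leq4\langle c,1-\mu\rangle+O(E)=O(E).$$
The set $\tilde J$ contains all but $O(E)$ elements of $\supp V_1$, so $\Lambda V_1$ contributes $o(1)$ to $\tilde\tau$. By \eqref{pigeon}, the inner vectors contribute at most $1/2+o(1)$. Thus \eqref{select} holds for the outer vectors and the complement of $\tilde J$. We obtain an outer block $V_2$ whose support meets that of $V_1$ in $O(E)$ indices.

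Put $k_1:=\lfloor\min(\kappa,\delta)/2\rfloor\gg\delta$. An outer block $V$ has $\ell(V)\geq1$ and $\kappa e(V)\leq\delta\ell(V)+O(E)$. By \eqref{xi}, at least $\delta-k_1/3$ of its coordinates are at least $\ell(V)-O(E/\delta)$. So $V_1$ and $V_2$ give a set $U\subset A'$ with
$$\#U>N-k_1,\qquad\kappa e(1_U)\leq2\delta+O(E).$$
For inner $x$, let $\theta_x:=x_{(k_1)}$. Lemma \ref{trunc}, applied to $x+\theta_x1_U$, and \eqref{kap} give
\begin{equation}\label{two}
(\delta-|c|)\theta_x+\kappa(\|x\|-\theta_x)\leq|x|-\langle c,x\rangle+\xi(x)+O(E\|x\|).
\end{equation}
Here $\delta-|c|\gg\delta$, since $\delta-|c|\geq\omega(J_0)-O(E)\geq\kappa|c|/\delta-o(\delta)$ by \eqref{om}.

Let $0\leq\rho_x\leq1$, and assume that $\mu^*:=\sum\rho_xx$ satisfies $\langle c,\mu^*\rangle\geq|c|-O(E)$. Put
$$H:=\sum\rho_x(\|x\|-\theta_x)\geq0,\qquad G:=\delta\sum\rho_x\theta_x+k_1H-|\mu^*|\geq0 .$$
Summing \eqref{two}, we get $(1-|c|/\delta)G+(\kappa-k_1)H\leq|c|(|\mu^*|/\delta-1)+O(E)$. Since $\delta\sum\rho_x\|x\|-|\mu^*|=G+(\delta-k_1)H$, it follows that
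\begin{equation}\label{flat}
\sum\rho_x\Delta(x)\leq\delta\sum\rho_x\|x\|-|\mu^*|=O\big(|c|\,(|\mu^*|/\delta-1)_++E\big).
\end{equation}
We have $\mu(A)\leq\delta+\delta\tau-r(1-\tau)$. So the choice $\rho_x=1$ gives $\sum\Delta(x)=O(|c|\tau+E)$. This suffices if $|c|\leq\sqrt\delta$.

Assume that $|c|>\sqrt\delta$. Put $\sigma_x:=|x_{J'}\wedge t_x|/|x|$ and $\rho_x:=1-\sigma_x$. Then $\sigma_x\|x\|=O(t_x)$. By \eqref{gap} and \eqref{full}, the vector $\sum\sigma_xx$ has sum $\delta\tau-O(E)$, of which $O(E)$ lies on $J_0$. Hence \eqref{flat} applies, with $|\mu^*|\leq\delta-r(1-\tau)+O(E)$, and its right side is $O(E)$. Moreover,
$$\sum\rho_x\|x\|\geq\langle c,\mu^*\rangle/|c|\geq1-O(E/\sqrt\delta),$$
so \eqref{flat} also shows that $r=O(E\sqrt\delta)$. Finally, Lemma \ref{queue}(iii) gives
$$\Delta(x)\leq g_x+\big(\#(J\cap\supp x)+N-\#J\big)\|x\| .$$
Therefore $\sum\sigma_x\Delta(x)=O(E+\tau E\sqrt\delta)=o(E\sqrt\delta)$. Together with \eqref{flat}, this proves the theorem.
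\end{proof}

\section{Some lemmas}
In this section $P$ runs through a sequence of points of degree exactly $\delta$ over $k$, only finitely many of which lie on any given curve. Then $h(P)\to\infty$. The cycle $y(P):=P_1+\dots+P_\delta$ is a $k$-point of $\Sym^\delta\P^2$. We pass to a subsequence with two properties. First, the $y(P)$ lie in a geometrically irreducible variety $Y$ over $k$, and only finitely many lie in any proper subvariety. Note that $d:=\dim Y\geq2$. Second, all the limits
$$\lim\frac{\lambda_{L_j,v}(P_p)}{\delta h(P)}\in[0,1]$$
exist. For fixed $v$ and $p$, at most two of them are nonzero. Call them $b_{vp}\geq a_{vp}\geq0$, and let $L_{vp}\neq L'_{vp}$ be the corresponding lines. Then
$$M:=\sum_{v,p}(a_{vp}+b_{vp})=\lim\frac1{h(P)}\sum_jm_S(L_j,P).$$

Complete $L_{vp},L'_{vp}$ to a coordinate system over $k$. Give the coordinates the weights $b_{vp},a_{vp},0$, and let $\nu_{vp}(f)$ be the least weight of a monomial of the form $f$.

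A \emph{section of degree $m$} is a symmetric form on $(\P^2)^\delta$ of degree $m$ in each group of variables. These are the sections of the powers of an ample line bundle on $\Sym^\delta\P^2$. For a section $G$, define $\nu_v(G)$ as the least weight of a monomial, using the weights of $\nu_{vp}$ in the $p$-th group. The norm $\Nm f:=\prod_pf(P_p)$ of a nonzero form is nonzero on $Y$, and $\nu_v(\Nm f)=\sum_p\nu_{vp}(f)$. Let $R_m$ be the $k$-space of restrictions to $Y$ of the sections of degree $m$. Each $\nu_v$ induces a filtration on $R_m$ and on its tensor powers.

\begin{lemma}\label{slope}
Let $U$ be a subspace of $R_m^{\otimes n}$. For each $v\in S$, let $(G_{vi})_i$ be a basis of $U$. Then $\sum_{v,i}\nu_v(G_{vi})\leq nm\dim U$.
\end{lemma}
\begin{proof}
Let $n=1$ and $y=y(P)$. In the Chow embedding, $h(y)=\delta h(P)+O(1)$ and
$$\log(\|y\|_v^m/|G(y)|_v)\geq(\nu_v(G)-o(1))h(y).$$
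Let $z$ be the vector of values at $y$ of a fixed basis of $U$. Each hyperplane contains $z$ for only finitely many $P$. So the Subspace Theorem gives
$$\sum_{v,i}\log(\|z\|_v/|G_{vi}(y)|_v)\leq(\dim U+\epsilon)h(z)+O(1).$$
Also $h(z)+\sum_{v\in S}\log(\|y\|_v^m/\|z\|_v)\leq mh(y)+O(1)$. These three inequalities prove the case $n=1$.

The assertion says that the maximal slope of the multifiltered space $R_m^{\otimes n}$ is at most $nm$. In characteristic zero, the maximal slope is additive under tensor products, by the theorem of Faltings and W\"ustholz \cite{FW} (see also \cite{A}). This gives the general case.
\end{proof}

For a form $f$ over $\bar k$, we apply the lemma to the norm of the product of the conjugates of $f$. This gives
\begin{equation}\label{liou}
\sum_v\nu_v(\Nm f)\leq\deg f .
\end{equation}
Next, embed $Y$ in $\P^{Q-1}$ by sections $z_1,\dots,z_Q$ over $k$ of one degree $m$, all nonzero on $Y$, with $z_j=\Nm L_j^m$ for $j\leq q$. Put $u_v:=(\nu_v(z_i)/m)_i$. Lemma \ref{slope} and \eqref{mum} give
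\begin{equation}\label{chow}
\sum_ve(u_v)\leq d+1 .
\end{equation}
At most $N=2\delta$ of $z_1,\dots,z_q$ vanish at a point. Let $w_v\in\R^q$ consist of the first $q$ coordinates of $u_v$. Then $\sum|w_v|=M$, and $\|\sum w_v\|\leq1$ by \eqref{liou}. Let $x_v\leq w_v$ be the vector whose $j$-th coordinate is the sum of $b_{vp}-a_{vp}$ over the $p$ with $L_{vp}=L_j$. It has at most $\delta$ nonzero coordinates.

The next lemma combines an interpolation determinant with Wirsing's idea \cite{W} of averaging over all choices of conjugates.

\begin{lemma}\label{det}
There are numbers $\mathcal R_v\geq0$ with $\sum_v\mathcal R_v\leq1$ and the following properties.

$(i)$ $3\delta\mathcal R_v\geq2\sqrt\delta\,\sum_pa_{vp}+\max\{\frac34|x_v|,\ |x_v|-\Delta(x_v)\}$.

$(ii)$ If $f$ is a nonconstant form and $\nu_{vp}(f)\geq g_p\deg f$ with $0\leq g_p\leq\theta$, then $4\delta\theta\,\mathcal R_v\geq(\sum_pg_p)^2$.
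\end{lemma}
\begin{proof}
Let $f_1,\dots,f_n$ be a basis of the ternary forms of degree $m$ over $k$. Take $n$ variable $\delta$-tuples $(P^l_1,\dots,P^l_\delta)$. For $\mathbf p\in\{1,\dots,\delta\}^n$ put $\mathcal D_{\mathbf p}:=\det(f_i(P^l_{p_l}))_{i,l}$. The product of all $\mathcal D_{\mathbf p}$ is a section of degree $m\delta^{n-1}$ in each tuple. It is nonzero on $Y^n$. Indeed, we can choose the tuples in $Y$ one after another, each avoiding finitely many curves, so that the rows stay independent for every $\mathbf p$. By Lemma \ref{slope}, the numbers
$$\mathcal R_v:=\liminf_{m\to\infty}\frac{\delta}{mn}\cdot\frac1{\delta^n}\sum_{\mathbf p}\nu_v(\mathcal D_{\mathbf p})$$
have sum at most $1$.

Suppose that some basis satisfies $\nu_{vp}(f_i)\geq mg_pc_i$, where the $c_i\in[0,1]$ have a limit distribution with quantile function $\psi$. Put $r(t):=\#\{p:g_p>t\}$. For almost all $\mathbf p$, each index occurs $n/\delta+o(n)$ times. Expanding the determinant, we obtain
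\begin{equation}\label{quant}
\mathcal R_v\geq\delta\int_0^\infty\int_0^{r(t)/\delta}\psi(a)\,da\,dt .
\end{equation}
For a basis adapted to the powers of a form $f$, we have $\psi(a)=1-\sqrt{1-a}\geq a/2$. With the Cauchy--Schwarz inequality, this proves (ii).

For (i), keep the coordinates fixed and regard $\mathcal R_v$ as a function of the weights $(b_{vp},a_{vp})_p$. It is homogeneous and superadditive, because $\nu_v(\mathcal D_{\mathbf p})$ is a minimum of linear functions. So it suffices to bound it in two special cases.

Suppose that one index has weights $(1,1)$ and the others have $(0,0)$. We use a basis adapted to the multiplicity at a point. Then $\psi(a)=\sqrt a$, and \eqref{quant} gives $3\delta\mathcal R_v\geq2\sqrt\delta$.

Suppose that $r$ indices have weights $(1,0)$ and the others have $(0,0)$. We use the product $f$ of the $r$ forms $L_{vp}$, with $g_p=1/r$ for these indices. With $\eta:=\sqrt{1-r/\delta}$, \eqref{quant} gives
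$$3\delta\mathcal R_v\geq r\Big(1-\frac{\eta^2}{(1+\eta)^2}\Big)\geq\max\Big\{\frac34r,\ r-\min(r,\delta-r)\Big\}.$$
We integrate this over the level sets of the vector $(b_{vp}-a_{vp})_p$. The vector $x_v$ arises from it by merging coordinates, and merging does not decrease $\Delta$, by convexity. This proves (i).
\end{proof}

For $y\in Y(\bar k)$, let $T_v(y)$ be the supremum of $\nu_v(G)/\deg G$ over the sections $G$ with $G(y)\neq0$. The filtrations are defined over $k$, so sections over $k$ and over $\bar k$ give the same supremum.

\begin{lemma}\label{plane}
Let $\#A=N-s$, $y\in Y_A$, $\theta>0$ and $T_v(y)\leq1.05\,\theta$. Put
$$\Xi:=|(w_v)_{A'}\wedge\theta|-(\delta+\tfrac34s)\theta .$$
Then one of the following holds.

$(a)$ $\mathcal R_v\geq10^{-10}\delta\theta$.

$(b)$ $\Xi\leq10^5\theta$.

$(c)$ $\Xi\leq\delta\theta/1000$, and $\Xi\leq32\,\nu_v(\Nm f)/\deg f$ for an irreducible form $f$ of degree at most $128$ that vanishes at more than $0.04\,\delta$ of the $\delta$ points of $y$.
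\end{lemma}
\begin{proof}
At most $s$ lines $L_j$ with $j\in A'$ meet $y$. Decrease the weights $a_{vp},b_{vp}$ so that the total weight of $L_j$ becomes $\min(w_{vj},\theta/4)$ for these lines, $\min(w_{vj},\theta)$ for the other $j\in A'$, and $0$ for $j\in A$. After reordering each pair, call the new data $a_p\leq b_p$, $L_p$, $L_p'$, $\nu_p$. Put $o_p:=L_p\cap L_p'$. If $b_p>\theta/4$, then $L_p$ misses $y$. Let
$$I:=\{p:\ b_p>\theta/4,\ a_p>0\},\qquad\Sigma:=\sum_{p\in I}a_p .$$
Then $\Xi\leq\sum_p(a_p+b_p-\theta)\leq\Sigma-\frac12\sum_p(\theta-b_p)$. Assume that (b) fails. Then
$$\Sigma\geq\Xi>10^5\theta,\qquad\sum_p(\theta-b_p)\leq2\Sigma .$$

We claim that coprime forms $F_1,F_2$ of the same degree $m$ satisfy
\begin{equation}\label{free}
\sum_{p\in I}\min\{\nu_p(F_1),\nu_p(F_2)\}\leq2\theta m .
\end{equation}
Indeed, the ideal sheaf $\mathcal J:=(F_1,F_2)^l$ has finite cosupport and the resolution
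$$0\to\mathcal O(-(l+1)m)^l\to\mathcal O(-lm)^{l+1}\to\mathcal J\to0 .$$
So $H^1(\mathcal J((l+1)m))=0$. The points $o_p$, $p\in I$, do not occur in $y$. Hence some form of degree $(l+1)m$ belongs to $\mathcal J$ at these points and vanishes at no point of $y$. We take its norm in the definition of $T_v(y)$ and let $l\to\infty$. This gives \eqref{free}.

For large $m$, consider the forms $F$ of degree $m$ with $\nu_p(F)\geq4\theta a_pm/\Sigma$ for all $p\in I$. The number of conditions is at most
$$\sum_{p\in I}\frac{(4\theta a_pm/\Sigma)^2}{2a_pb_p}+O(m)=\eta\,\frac{m^2}2+O(m),\qquad\text{where }\eta<\frac{64\theta}{\Sigma}.$$
So the greatest common divisor $F_0$ of these forms has degree at most $64\theta m/\Sigma$. Applying \eqref{free} to two coprime quotients $F/F_0$, we get $\sum_{I}\nu_p(F_0)\geq2\theta m$. Thus some irreducible factor $f$ of $F_0$, of degree $n$, satisfies
\begin{equation}\label{curve}
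\sum_{p\in I}\nu_p(f)\geq n\Sigma/32 .
\end{equation}

Suppose that $n\geq3$. The Hessian $H$ of $f$ has degree $3n-6$ and is prime to $f$. In the coordinates of $\nu_p$, each term of the Hessian determinant has a factor with no derivative in the variable $L_p$. Hence $\nu_p(H)\geq\nu_p(f)-2a_p$. Apply \eqref{free} to $f^3$ and to $H$ times the sixth power of a linear form. We get $n\Sigma/32\leq2\Sigma+6\theta n$. So $n\leq128$ in all cases.

Each $L_j$ has total weight at most $\theta$. By \eqref{curve}, $f$ is none of the $L_p$, and so $\nu_p(f)\leq na_p$. If $\Sigma\geq\delta\theta/1000$, then \eqref{curve} and Lemma \ref{det}(ii) give (a). Assume that $\Sigma<\delta\theta/1000$. Then both inequalities in (c) hold.

Let $i$ be the number of points of $y$ at which $f$ vanishes, and suppose that $i\leq0.04\,\delta$. Put
$$I_1:=\{p\in I:f(o_p)=0\},\qquad\Sigma_1:=\sum_{p\in I_1}a_p,\qquad I_2:=\{p:b_p\geq0.95\,\theta\}.$$
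Then $\Sigma_1\geq\Sigma/32$, $\ n\theta/\Sigma_1<0.05$, and $\#I_2\geq0.96\,\delta$. For large $m$, take the products
$$\prod_{p\in I_1}L_p^{\lfloor ma_p/\Sigma_1\rfloor},\qquad f^{\lfloor m\theta/\Sigma_1\rfloor}\prod_{p\in I_2}L_p^{\lfloor0.95\,m/\delta\rfloor}.$$
Complete them to forms $F_1,F_2$ of degree $m$ by factors that miss $y$. Put $\gamma_p:=a_pb_p/\Sigma_1$ for $p\in I_1$ and $\gamma_p:=0$ otherwise, so that $\sum\gamma_p\geq\theta/4$. Up to $O(1)$, both $\nu_p(F_1)$ and $\nu_p(F_2)$ are at least $m\gamma_p$. For $p\in I_2$, the second is at least $m\gamma_p+0.9\,m\theta/\delta$.

The coefficient of $\lambda^i$ in $\Nm(F_2+\lambda F_1)$ is a section that does not vanish at $y$. Each of its terms contains $F_2(P_p)$ for at least $0.92\,\delta$ indices $p\in I_2$. Therefore $T_v(y)\geq(0.25+0.9\cdot0.92)\theta>1.05\,\theta$, a contradiction. So (c) holds.
\end{proof}

\section{Proof of Theorem \ref{main}}
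We keep the notation of Section 4 and first prove that
\begin{equation}\label{goal}
M\leq4\delta\ \text{ for all }\delta,\qquad M\leq3\delta\ \text{ for }\delta\geq\delta_1,
\end{equation}
where $\delta_1$ is an absolute constant. We may assume that $M>3\delta$, and then $q>N$. Put $\mu:=\sum x_v$ and $\alpha:=\sum_{v,p}a_{vp}$, so that $M=|\mu|+2\alpha$. Lemma \ref{det}(i) gives $\frac34|\mu|+2\sqrt\delta\,\alpha\leq3\delta$. Hence $M\leq4\delta$ and $2\alpha\leq3\sqrt\delta$.

Now put $K:=3\cdot10^{10}$ and $d_0:=10^{13}$, and let $\delta$ be large.

\medskip
{\bf Case 1: $d\leq d_0$.} We have $E:=3\delta-|\mu|<2\alpha\leq3\sqrt\delta$. By \eqref{liou} and \eqref{chow}, Theorem \ref{stab} applies to the vectors $x_v$. With Lemma \ref{det}(i) it gives
$$2\sqrt\delta\,\alpha\leq E+\sum\Delta(x_v)\leq E\sqrt\delta .$$
Thus $M=3\delta-E+2\alpha\leq3\delta$.

\medskip
{\bf Case 2: $d>d_0$.} We first choose the embedding. The sets $\{T_v\leq t\}$ are Zariski closed, so $T_v$ attains a minimum $\theta$ on each nonempty $Y_A$. For each of the finitely many pairs $(v,A)$, take finitely many sections $G$ of two kinds. Those of the first kind have $\nu_v(G)/\deg G\geq(1-\frac1{3\delta})\theta$ and no common zero on $Y_A$. Those of the second kind have $\nu_v(G)/\deg G>1.05\,\theta$ and cut out $\{T_v\leq1.05\,\theta\}$ on $Y$. We include powers of all these sections among the $z_i$.

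Apply Proposition \ref{weights} with $C=3\delta-K$. Then $\kappa D=\delta+s-K$ and $\kappa(d+1)\leq3\delta$. So $s+1\geq D\geq(d+1)/4$, and therefore
\begin{equation}\label{room}
\Big(1-\frac1{3\delta}\Big)\kappa D\geq\delta+0.9\,s+10^5 .
\end{equation}
For the components $W$ of $\phi$, put $\pi_W:=\phi_W(\dim W+1)/D$. These numbers have sum $1$.

We attach to each $W$ a set $\mathcal G_W$ of curves. If $s>\delta/100$, it is empty. Let $s\leq\delta/100$. A point $y\in W$ meets the $2\delta-s$ lines indexed by $A$. So it contains at least $\delta-s$ distinct intersection points of pairs of these lines. As $W$ is irreducible, one set of $\delta-s$ such points occurs in all $y\in W$. Let $\mathcal G_W$ consist of the irreducible curves of degree at most $128$ through at least $0.03\,\delta$ points of this set. Two such curves have at most $128^2$ common points, so $\#\mathcal G_W\leq33$.

Fix $v$, and put $w:=(w_v)_{A'}$. We claim that
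\begin{equation}\label{local}
|w|\leq\kappa e_\phi(u_v)+2\cdot10^{10}\,\mathcal R_v+32\sum_W\pi_W\sum_{f\in\mathcal G_W}\frac{\nu_v(\Nm f)}{\deg f}.
\end{equation}
Let $\theta=T_v(y_0)$ be the minimum of $T_v$ on $Y_A$. Every line with $w_j>\theta$ meets $y_0$, so there are at most $s$ such lines. Let $t\geq\theta$. For each $W$, let $t_W\leq t$ be such that the $z_i$ with $u_{vi}\geq t_W$ have no common zero on $W$. By Lemma \ref{trunc}(i) and Proposition \ref{weights}(iii),
\begin{equation}\label{serve}
\kappa e_\phi(u_v)\geq|(w-t)_+|+\sum_W\pi_W\,\kappa D\,t_W .
\end{equation}
The value $t_W=(1-\frac1{3\delta})\theta$ is always allowed, and we use it unless we say otherwise.

If $\mathcal R_v\geq10^{-10}\delta\theta$, take $t=\theta$. Since $|w\wedge\theta|\leq2\delta\theta$, \eqref{local} follows. Otherwise $\theta>0$, and Lemma \ref{plane} at $y_0$ gives $\Xi\leq\delta\theta/1000$. If $s>\delta/100$, then $|w\wedge\theta|\leq(\delta+0.85\,s)\theta$. So \eqref{room} and \eqref{serve} with $t=\theta$ give \eqref{local}.

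If $s\leq\delta/100$, take $t=1.05\,\theta$. Then
$$|w\wedge t|\leq(\delta+0.8\,s)\theta+\Xi\leq\delta t .$$
If $T_v>t$ on all of $W$, we take $t_W=t$, and then $|w\wedge t|\leq\kappa Dt_W$. Otherwise we apply Lemma \ref{plane} at a point of $W$ where $T_v\leq t$. Either (b) holds, or (c) holds with $f\in\mathcal G_W$. By \eqref{room},
$$|w\wedge t|\leq\kappa Dt_W+32\sum_{f\in\mathcal G_W}\frac{\nu_v(\Nm f)}{\deg f}.$$
Averaging over $W$ and using \eqref{serve}, we obtain \eqref{local} in this case too.

We now sum \eqref{local} over $v$. By Proposition \ref{weights}, \eqref{liou} and \eqref{chow},
\begin{align*}
M&\leq|c|+\sum_v\big(\langle\omega,(w_v)_A\rangle+w_v(A')\big)\\
&\leq|c|+\kappa(d+1)+2\cdot10^{10}+32\cdot33<3\delta .
\end{align*}
This proves \eqref{goal}.

\medskip
We now deduce the theorem. Let $\delta\geq\delta_0:=\frac43\delta_1$ and $\epsilon>0$. Suppose that the points $P$ of degree at most $\delta$ with
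\begin{equation}\label{bad}
\sum_jm_S(L_j,P)>(3\delta+\epsilon)h(P)
\end{equation}
do not lie on finitely many lines. If they are Zariski dense, they contain a sequence as in Section 4, of some degree $\delta'\leq\delta$. For this sequence $M\geq3\delta+\epsilon$. This contradicts the first bound in \eqref{goal} if $\delta'<\delta_1$, and the second if $\delta'\geq\delta_1$.

So infinitely many of these points lie on an irreducible curve of degree $n\geq2$. Let $Z$ be its normalization, and let $O_1,\dots,O_r$ be the points of $Z$ over the lines $L_j$. After enlarging $k$, all of these are defined over $k$. Let $h_1$ be a height on $Z$ attached to a divisor of degree one, so that $h=(n+o(1))h_1$. Vojta's inequality \cite{V} and the bound of Song and Tucker \cite{ST} for the arithmetic discriminant give Wirsing's theorem on $Z$. It states that, for points of degree at most $\delta$,
$$\sum_im_S(O_i,P)\leq(2\delta+o(1))h_1(P).$$
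Each term is also at most $(1+o(1))h_1(P)$.

Let $n_i$ be the multiplicity of $O_i$ in the pullback of $\sum L_j$. Number the points so that $n_1\geq n_2\geq\cdots$. Here $r\geq2$, since \eqref{bad} forces $q>3\delta$. At most two of the lines pass through the image of $O_i$. Hence $n_i\leq n+l_i$, where $l_i$ is the order at $O_i$ of a general line through that image. A line through the images of $O_1$ and $O_2$ shows that $l_1+l_2\leq n$. So $n_1+n_2\leq3n$, and
\begin{align*}
\sum_jm_S(L_j,P)&\leq\big(n_1+(2\delta-1)n_2+o(1)\big)h_1(P)\\
&\leq\big(\delta(n_1+n_2)+o(1)\big)h_1(P)\leq(3\delta+o(1))h(P).
\end{align*}
This contradicts \eqref{bad}. Therefore $\mathcal C(\delta)\leq3\delta$, and the example of Section 1 gives equality. \hfill$\square$

\end{document}
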